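\documentclass[a4paper]{article}
\title{A divisibility in the Iwasawa main conjecture\\ for Bianchi modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{ithm}{Theorem}
\newtheorem{icor}[ithm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{ntn}{Notation}
\newtheorem*{rem}{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}\newcommand{\TT}{\mathbb T}\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}\newcommand{\DD}{\mathcal D}\newcommand{\sT}{\mathsf T}
\newcommand{\pp}{\mathfrak p}\newcommand{\qq}{\mathfrak q}\newcommand{\mm}{\mathfrak m}
\newcommand{\fP}{\mathfrak P}\newcommand{\fF}{\mathfrak F}\newcommand{\eps}{\varepsilon}
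\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\St}{\mathrm{St}}
\newcommand{\BM}{\mathrm{BM}}\newcommand{\Sel}{\mathrm{Sel}}\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\ord}{\mathrm{ord}}\newcommand{\diag}{\mathrm{diag}}

\begin{document}
\maketitle

\begin{abstract}
The $p$-adic $L$-function of an ordinary Bianchi modular form is expected to generate the characteristic ideal of a Selmer group over the $\Z_p^2$-extension. For split $p$, and under a large image hypothesis, we prove that it lies in this ideal. The result is integral, includes weight two, and assumes nothing about $\mu$-invariants. In particular, it bounds the rank of an elliptic curve over an imaginary quadratic field by the order of vanishing of its $p$-adic $L$-function. In place of an Euler system, the proof uses modular symbols for $\GL_3$.
\end{abstract}

\section*{Introduction}
The main conjecture of Iwasawa theory predicts that $p$-adic $L$-functions measure Selmer groups. For modular forms over $\Q$, Kato \cite{Kat} proved that the characteristic ideal of the Selmer group divides the $p$-adic $L$-function, and Skinner and Urban \cite{SU} proved the converse in many cases. Over an imaginary quadratic field $K$, both sides of the conjecture exist. Williams \cite{Wil} constructed the $p$-adic $L$-function of a Bianchi modular form, and the Galois representation is available by \cite{HLTT,Sch}. But Bianchi manifolds are not algebraic varieties, and Kato's Euler system has no evident analogue on them. In this paper we prove the analogue of his theorem by a different route.

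Let $\Phi$ be a cuspidal Bianchi newform of level $\mathfrak n$, trivial character and weight $(k,k)$, with $k\geq0$ even; elliptic curves correspond to $k=0$. Let $\OO$ be the ring of integers, with uniformiser $\varpi$, in a large enough finite extension of $\Q_p$. Let $\rho:G_K\to\GL_2(\OO)$ be the Galois representation of $\Phi$, twisted so that $\det\rho=\eps^{-1}$, where $\eps$ is the cyclotomic character. Write $\rho^c$ for its conjugate. We assume:
\begin{itemize}
\item[(H1)] $p\geq5$ splits in $K$ and is prime to $\mathfrak n$ and to the class number of $K$;
\item[(H2)] for both $v|p$, the Hecke eigenvalue $a_v$ is not congruent to $0$ or $\pm1$ modulo $\varpi$;
\item[(H3)] the image of $(\rho,\rho^c)$ contains $\SL_2(\Z_p)\times\SL_2(\Z_p)$.
\end{itemize}
The last condition excludes CM forms and twists of base change. Let $K_\infty$ be the compositum of $K(\mu_p)$ and the $\Z_p^2$-extension of $K$, and put $\mathcal G=\mathrm{Gal}(K_\infty/K)$ and $\Lambda=\OO[[\mathcal G]]$. Let $L_p(\Phi)\in\Lambda$ be the $p$-adic $L$-function, formed with any period that makes the modular symbol integral. Let $\mathcal X$ be the dual of Greenberg's Selmer group of $\rho\eps\otimes\Q_p/\Z_p$ over $K_\infty$. In Section \ref{final}, we prove:

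\begin{ithm}\label{main}
Under (H1)--(H3), the $\Lambda$-module $\mathcal X$ is torsion, and its characteristic ideal divides $L_p(\Phi)$ in $\Lambda$.
\end{ithm}

\begin{icor}\label{curves}
Let $E/K$ be a modular elliptic curve without CM that is not geometrically isogenous to its conjugate. For every $p$ satisfying (H1)--(H3), and hence for a density one set of split primes, we have
\[\mathrm{rank}\,E(K)\leq\mathrm{corank}\,\Sel_{p^\infty}(E/K)\leq\ord_{\mathbf 1}L_p(E).\]
If $L(E/K,1)\neq0$, then the order of $\Sel_{p^\infty}(E/K)$ is finite and divides $L_p(E)(\mathbf 1)$.
\end{icor}

Here $\mathbf 1$ is the trivial character. For the modularity of such curves, see \cite{CN,OAI}. We do not prove the opposite divisibility.

The proof has an automorphic half and a Galois half. The first ends with the following statement, which we prove for all twists of $\Phi$ by suitable characters of $p$-power order (see Theorem \ref{ratio}).

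\begin{ithm}\label{introratio}
Let $\lambda$ be a $p$-adic character of $\mathcal G$. If the Selmer group of $\rho\eps\lambda$, relaxed at the bad primes, vanishes, then $L_p(\Phi)$ divides its translate by $\eps$ in the local ring at $\lambda$.
\end{ithm}

We study the homology of $\GL_3/K$ at the Eisenstein system $\rho\oplus\chi$, where $\chi=(\lambda\eps)^{-1}$. The boundary has two parts, one for each class of maximal parabolic subgroups. We show that the Bianchi manifold itself gives a cycle whose two boundary values are $L_p(\Phi)$ and its translate. This is a topological computation, so it applies in weight two, where there is no classical Eisenstein series of the right weight. It then suffices to show that all of the homology comes from one part of the boundary. If the Selmer group vanishes, the rest has codimension at least three over a certain Iwasawa algebra. A vanishing theorem for Ash--Rudolph symbols, together with Poincar\'e duality, shows that it has codimension at most two if it is non-zero.

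Theorem \ref{introratio} points in the direction opposite to Theorem \ref{main}, and it gives no information about multiplicities. In the second half, we add twisting variables at auxiliary primes until a given factor of the characteristic ideal lies in the same irreducible divisor as an Euler factor. The $p$-adic $L$-function visibly vanishes along the Euler factor, and we use Theorem \ref{introratio} to show that it then vanishes on the whole divisor.

\medskip\noindent\textbf{Comparison to relevant literature:} The closest result is that of Loeffler and Zerbes \cite{LZ}. Using an Euler system for $\mathrm{GSp}_4$, they prove the cyclotomic divisibility for curves as in Corollary \ref{curves}, under an unproved deformability hypothesis on the eigenvariety. Constructing Selmer classes from Eisenstein congruences goes back to Ribet \cite{Rib}. Doing so in Betti cohomology is an idea of Harder, carried out for Hecke characters of $K$ by Berger \cite{Ber}. Our dimension count is modelled on that of Calegari and Emerton \cite{CE2}. Section \ref{lgc} combines the degree shifting of \cite{ACC,CN,Hev} with Pan's approach to the centre of the category of representations of $\GL_2(\Q_p)$ \cite{Pan}; see \cite{Iva} for related work on $\GL_2$ over larger CM fields. The auxiliary variables are those of the horizontal $p$-adic $L$-functions of Kriz and Nordentoft \cite{KN}. We handle them with Sweeting's ultraprimes \cite{Swe}, and choose them by Kolyvagin's method.

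\section{$p$-adic $L$-functions and Selmer Groups}\label{bianchi}
We first put the two sides of the main conjecture into the form we need.

\begin{ntn}
Write $p=\pp\bar\pp$, $K_p=K\otimes\Q_p$ and $\OO_p=\OO_K\otimes\Z_p$, and let $\A^p$ be the finite adeles of $K$ away from $p$. Uniformisers correspond to geometric Frobenius elements, and $\omega=\eps\bmod p$. Let $\pi$ be the representation with trivial central character attached to $\Phi$. Its Hecke eigenvalue at a good prime $v$ is $t_v=\mathrm{tr}\,\rho(\mathrm{Frob}_v)$.

By \cite{AHTW} and weak admissibility, at $v|p$ the representation $\rho$ has a subrepresentation $\rho_v^+$ with quotient $\rho_v^-$. As characters of $K_v^\times$, these take the values $\alpha_v$ and $\alpha_v^{-1}$ at $p$, where $\alpha_v$ is the unit root. We combine them into characters $\rho^\pm$ of $K_p^\times$. By (H2), the numbers $\alpha_v,1,\alpha_v^{-1}$ are distinct modulo $\varpi$. As $\pi_v$ is generic and unitary, $\alpha_v$ has complex absolute value greater than $1$.

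Fix a finite conjugation-stable set $S_0$ of primes that contains the divisors of $p\mathfrak n\,\mathrm{disc}(K)$ and is large enough to allow neat levels. We enlarge $\OO$ when necessary. A \emph{branch} is one of the $p-1$ local factors of $\Lambda$, or of an algebra of power series over it.
\end{ntn}

\subsection{Modular Symbols}
Let $\St(W)$ be the Steinberg module of a $K$-vector space $W$, so that $\St(K^2)=\mathrm{Div}^0(\PP^1(K))$. For characters $\delta=(\delta_1,\dots,\delta_n)$ of $K_p^\times$, let $I(\delta)$ be the unnormalised continuous induction from the lower triangular Borel subgroup of $\GL_n(K_p)$. It consists of sections of a line bundle on the flag variety. The stabiliser of a flag acts on the fibre through $\delta_1$ on the top quotient, down to $\delta_n$ on the line.

Put $\delta_\pi=(\rho^+,\rho^-\eps)$. For a tame level $U'$, the dual of
\begin{equation}\label{sym}
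\varprojlim_m\big(\St(K^2)\otimes C_c(\GL_2(\A^p)/U')\otimes I(\delta_\pi)/p^m\big)_{\GL_2(K)}
\end{equation}
is the space of measure-valued Bianchi modular symbols with $U_v=\alpha_v$ for $v|p$. The control theorem \cite{Wil,BW} in slope zero and multiplicity one therefore give a $\GL_2(K)$-invariant pairing
\[\langle\ ,\ \rangle:\St(K^2)\times\big(\pi^p\otimes I(\delta_\pi)\big)\longrightarrow\OO[1/p].\]
After inverting $p$, it identifies $(\pi^p)^{U'}$ with the dual of the generalised $\pi$-eigenspace of (\ref{sym}). We scale it to be integral on integral sections and all translates of the new vector $w_0$.

For a $p$-adic idele class character $\lambda$, let $\varphi_\lambda$ be the section supported on $\OO_p^\times\subset\PP^1(K_p)$, with value $1$ at $1$, on which $\diag(\OO_p^\times,1)$ acts by $\lambda^{-1}$. Set
\[\LL(w,\lambda)=\sum_a\lambda(a)\big\langle\{0\}-\{\infty\},\ \diag(a,1)w\otimes\varphi_\lambda\big\rangle.\]
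Here $a\in(\A^p)^\times$ runs over a ray class group whose modulus $\mathfrak f$ is prime to $p$ and large enough for the sum to make sense. We divide by the number of units congruent to $1$ modulo $\mathfrak f$. Increasing $\mathfrak f$ multiplies the sum by a non-zero integer. Williams' definition is $L_p(\Phi)(\lambda)=\LL(w_0,\lambda)$, up to the inversion $\lambda\mapsto\lambda^{-1}$.

Let $\Sigma$ be a finite set of degree one primes $q\notin S_0$ with $Nq\equiv1\bmod p$. Let $\Delta_q$ be the $p$-part of the ray class group modulo $q$. By (H1), it is cyclic and generated by inertia at $q$. Put $\Lambda_\Sigma=\Lambda[\prod_q\Delta_q]$ and $S=S_0\cup\Sigma\cup\bar\Sigma$. Define $\LL_\Sigma\in\Lambda_\Sigma$ by
\[\LL_\Sigma(\lambda)=\LL(w_\Sigma,\lambda),\qquad w_\Sigma=\prod_{q\in\Sigma}\begin{pmatrix}\varpi_q&1\\0&1\end{pmatrix}w_0,\qquad\mathfrak f=\prod_{q\in\Sigma}q.\]

\begin{lem}\label{Lprops}
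\begin{itemize}
\item[(i)] The image of $\LL_{\Sigma\cup\{q\}}$ in $\Lambda_\Sigma$ is $(t_q-\sigma_q-\sigma_q^{-1})\LL_\Sigma$, where $\sigma_q$ is the Frobenius element.
\item[(ii)] Let $\theta$ be an $\OO$-valued character of $\prod\Delta_q$ that is non-trivial on each factor. If $w$ is spherical outside $S$, then $\lambda\mapsto\LL(w,\lambda\theta)$ is a multiple of $\lambda\mapsto\LL_\Sigma(\lambda\theta)$ in $\Lambda[1/p]$. Inversion exchanges the ideals so obtained for $\theta$ and $\theta^{-1}$.
\item[(iii)] $L_p(\Phi)=\LL_\emptyset$ is non-zero on each branch.
\end{itemize}
\end{lem}
\begin{proof}
Part (i) is the coset decomposition of $T_q$. For (ii), the functional $w\mapsto\LL(w,\lambda\theta)$, normalised by volume, is equivariant for the diagonal torus at $S$. By local uniqueness, it is proportional to the product of the local zeta integrals divided by their $L$-factors. These quotients are Laurent polynomials, and are units on $w_\Sigma$. The last assertion follows by applying the Weyl element.

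Part (iii) follows by Rohrlich's method \cite{Roh}. Fix $j$, and average $L(\pi\otimes\omega^j\xi,1/2)$ over the characters $\xi$ of $p$-power order and conductor $\pp^n$. Use the approximate functional equation with sums of lengths $p^{n(1+\eta)}$ and $p^{n(1-\eta)}$, for small $\eta>0$. In the first sum, only ideals in a bounded number of ray classes modulo $\pp^{n-1}$ survive. There are $O(1+Y/p^n)$ of norm at most $Y$, and each fixed ideal other than $(1)$ eventually disappears. With any non-trivial bound towards the Ramanujan conjecture, this sum is $1+o(1)$. In the second sum, the root numbers average to a bounded number of Kloosterman sums divided by $p^n$, which is $O(p^{-n/2})$. By the Rankin--Selberg bound, that sum is $o(1)$. Now apply the interpolation formula.
\end{proof}

\subsection{Selmer Complexes}\label{selmer}
Put $\sT=\rho\eps$. Let $C_\Sigma$ be the Selmer complex \cite{Nek} of $\sT\otimes\Lambda_\Sigma$, with the Greenberg conditions at $p$, the unramified conditions at the other primes of $S_0$, and no condition at $\Sigma$. The following are standard consequences of the irreducibility of $\bar\rho$, of (H2), and of global duality.
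\begin{itemize}
\item[(S1)] $C_\Sigma$ is represented by a square matrix in degrees $1$ and $2$, of size bounded in terms of $|\Sigma|$. Let $D_\Sigma$ be its determinant.
\item[(S2)] The image of $D_{\Sigma\cup\{q\}}$ in $\Lambda_\Sigma$ is $D_\Sigma E_q$, up to a unit. Here, for $v\notin\Sigma$ prime to $p$, $E_v(\lambda)$ is the determinant of $\mathrm{Frob}_v-1$ on $H^1(I_v,\sT\otimes\lambda)[1/p]$.
\item[(S3)] The dual of $C_\Sigma$ is the Selmer complex for the inverse character and the dual local conditions. In particular, if $\lambda$ is ramified at every $q\in\Sigma$, then $D_\Sigma(\lambda)=0$ if and only if $D_\Sigma(\lambda^{-1})=0$.
\item[(S4)] Up to inversion, $H^2(C_\emptyset)$ and $\mathcal X$ agree outside codimension two.
\end{itemize}
We also write
\[\Sel_S(\lambda)=\ker\Big(H^1(G_{K,S},\rho\eps\lambda)[1/p]\longrightarrow\bigoplus_{v|p}H^1(K_v,\rho_v^-\eps\lambda)[1/p]\Big).\]
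This vanishes if $D_\Sigma(\lambda)\neq0$ and $E_v(\lambda)\neq0$ for all $v\in S\smallsetminus\Sigma$ prime to $p$.

\section{The Homology of $\GL_3$}\label{gl3}
In this section we define the ordinary homology of $\GL_3$ for a maximal parabolic subgroup, and compute the contribution of the boundary.

\begin{ntn}
Until the end of Section \ref{cycle}, fix $\Sigma$ and a character $\lambda_0:\Lambda_\Sigma\to\OO$ that is ramified at every $q\in\Sigma$. Put $\chi_0=(\lambda_0\eps)^{-1}$; its reduction is a power of $\omega$. Let $V=K^3$, $G=\GL(V)$ and $G_p=G(K_p)$. Let $P$ be the stabiliser of the plane $W=\langle e_1,e_2\rangle$, let $P'$ be that of the line $\langle e_1\rangle$, and let $B=P\cap P'$. Let $Q=LN\subset G_p$ be the stabiliser of $\langle e_3\rangle$. Thus $G_p/Q=\PP^2(K_p)$ and $L=\GL_2(K_p)\times Z$, with $Z=K_p^\times$. Let $U\subset G(\A^p)$ be a sufficiently deep principal congruence subgroup, maximal outside $S$.
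\end{ntn}

\subsection{Definitions}
For a smooth $p$-power torsion representation $\Pi$ of $G_p$, set $\mathcal F(\Pi)=C_c(G(\A^p)/U)\otimes\Pi$. Define
\[H_i(G,\Pi)=H_i(G(K),\mathcal F(\Pi)),\qquad H_i^{\BM}(G,\Pi)=H_{i-2}(G(K),\St(V)\otimes\mathcal F(\Pi)),\]
and define $H_i(P,\Pi)$, $H_i(P',\Pi)$ and $H_i(B,\Pi)$ like the first of these. When $\Pi=C_c(G_p/J)$ with $J$ compact open, these are the homology and Borel--Moore homology of the $8$-dimensional locally symmetric space $Y_{UJ}$, and the homology of its boundary strata. Let $H_i'(\Pi)$ be the homology of $G$ relative to $P'$.

The Hecke algebra acts on the homology of the stabiliser of a subspace $W'$ through its Levi quotient. In terms of Galois representations, a pair $(r_{W'},r_{V/W'})$ gives
\begin{equation}\label{satake}
r_{V/W'}\oplus r_{W'}\,\eps^{-\dim V/W'}.
\end{equation}
We use throughout Scholze's theorem \cite[\S V.4]{Sch}, which attaches Galois determinants, unramified outside $S$, to the reduced Hecke algebras of $\GL_n/K$ with torsion coefficients.

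Consider the algebra generated by the Hecke operators outside $S$ and by $Z$. Let $x$ be its point given by $\rho\oplus\chi_0$ and by the character $\rho^-\eps^2$ of $Z$. Let $\mm$ be the maximal ideal below $x$, and let $\TT$ be the profinite completion at $\mm$. \emph{All homology of $G$ and its parabolic subgroups is from now on localised at $\mm$}, ignoring $Z$ when it does not act. We say that a module \emph{vanishes at $x$} if it is killed by some $f\in\TT$ with $x(f)\neq0$.

As $\bar\rho$ is irreducible, $H_*(B,\Pi)=0$ for every smooth representation $\Pi$ of $B(K_p)$. The chain complex of the Tits building then gives a long exact sequence
\begin{equation}\label{les}
\cdots\to H_i(P,\Pi)\oplus H_i(P',\Pi)\to H_i(G,\Pi)\to H_i^{\BM}(G,\Pi)\to H_{i-1}(P,\Pi)\oplus H_{i-1}(P',\Pi)\to\cdots.
\end{equation}
Moreover $H_{i}(P,\Pi)=H_{i-1}(P(K),\St(W)\otimes\mathcal F(\Pi))$, and the boundary map is induced by the residue $\St(V)\to\St(W)$. The same holds for $P'$ and $\St(V/e_1)$.

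To compute with strata, we need the homology of a vector group $N'$ over $\Q$ with coefficients in a smooth $N'(\A_f)$-module killed by $p^m$. As $N'(\Q)$ is a union of lattices, $H_j(N'(\Q),-)$ is the direct limit of the continuous homology of the compact open subgroups of $N'(\A_f)$. So it depends only on the coinvariants away from $p$, and it carries an action of the adelic points of any group acting compatibly on $N'$ and the module. At $p$, the K\"unneth formula reduces us to the following cases.

\begin{lem}\label{unip}
For the group $\Q_p$:
\begin{itemize}
\item[(i)] the trivial module has homology in degree $0$ only;
\item[(ii)] $C_c(\Q_p)$ has homology in degree $1$ only, freely generated by $[\Z_p]\otimes1_{\Z_p}$, and scaling by $b$ acts on it by $\eps(b)=b|b|$;
\item[(iii)] $C_c(\Q_p/p^n\Z_p)$ has homology of rank one in degrees $0$ and $1$, and the latter vanishes in the inverse limit over $n$.
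\end{itemize}
\end{lem}
\begin{proof}
The inclusion $p\Z_p\subset\Z_p$ is multiplication by $p$ on $H_1$, which gives (i) and (iii). The difference operator on $C(\Z_p,\Z/p^m)$ is surjective with kernel the constants, and $[\Z_p]\otimes1_{\Z_p}$ is the image of $[p\Z_p]\otimes1_{p\Z_p}$. This gives (ii).
\end{proof}

\subsection{Ordinary Parts}
Let $L_0=L(\OO_p)$, with principal congruence subgroups $L_n$. Put $\Omega=\OO[[L_1]]$ and
\[\Pi_n=C_c(G_p/NL_n,\OO/p^n),\qquad J_n=N^{\mathrm{op}}(\OO_p)L_nN(p^n\OO_p).\]
The map $1_{gJ_n}\mapsto1_{gJ_nN}$ identifies $\Pi_n$ with the direct limit of $C_c(G_p/J_n,\OO/p^n)$ under the operator $U_p$ of $Q$. So $H_i(G,\Pi_n)$ is the ordinary part of $H_i(Y_{UJ_n},\OO/p^n)$.

\begin{dfn}
Let $M_i$, $M_i^{\BM}$, $M_i'$, $M_i(P)$ and $M_i(P')$ be the inverse limits over $n$ of the corresponding homology groups of $\Pi_n$. Let $M_i^!$ be the image of $M_i$ in $M_i^{\BM}$.
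\end{dfn}

The group $L$ acts by right translation. By Hida theory (see \cite{Eme}, \cite[\S5.2]{ACC} and \cite{Hev}), each of the first five families is the homology of a perfect complex over $\Omega$ whose derived coinvariants recover the finite levels. Their Pontryagin duals are admissible representations of $L$. Replacing $Q$ by a Borel subgroup, with diagonal torus $T$, gives the \emph{Borel-ordinary} homology.

\begin{prop}\label{hida}
\begin{itemize}
\item[(i)] There is a $\TT$-equivariant spectral sequence $\mathrm{Ext}^j_\Omega(M_i',\Omega)\Rightarrow M'_{8-i-j}$.
\item[(ii)] If $f\in\TT$ kills every $M'_i$, then a fixed power of $f$ kills $H_i'(\Ind_Q^{G_p}\sigma)$ for all $i\leq4$ and all admissible torsion representations $\sigma$ of $L$.
\item[(iii)] The Borel-ordinary homology of $G$ relative to $P'$ is torsion over $\OO[[T(\OO_p)]]$.
\end{itemize}
\end{prop}
\begin{proof}
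The boundary of $Y_{UJ_n}$ is the union of the closed strata of types $P$ and $P'$, glued along their common boundary. Lefschetz duality pairs homology relative to one with homology relative to the other, and transposes Hecke operators. The inverse transpose, followed by conjugation by a central element of $L$, preserves $UJ_n$. It exchanges the two types and transposes the Hecke operators back. So the complex computing $M'$ is self-dual, which gives (i).

The complex at finite level is a derived tensor product of the one over $\Omega$, so (ii) holds for the compact inductions from the groups $L_n$. Resolving $\sigma$ by sums of these gives (ii) in general.

For (iii), specialise each component at a dominant weight for which the gaps in the infinitesimal character at $\pp$ all differ from those at $\bar\pp$. No cusp form on $\GL_2$ or $\GL_3$ contributes in such a weight, by purity. By \cite{Fra}, only sums of three characters occur, so the localised complex is rationally acyclic there.
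\end{proof}

\begin{prop}\label{bdry}
We have $M_i(P)=0$ unless $i=1$, and $M_i(P')=0$ unless $i=3$. Both $M_1(P)$ and $M_3(P')$ are dual to representations parabolically induced from $T$. On the factor $\GL_2(K_v)$, the two inducing characters have residual values $\alpha_v$ and $1$ at $p$.
\end{prop}
\begin{proof}
Filter $\Pi_n$ by the orbits of the parabolic subgroup on $\PP^2(K_p)$. At each $v|p$ there are two orbits. Consider the complement of $\PP(W)$ for $P$, or the fixed point for $P'$. On this orbit, the factor $K_v^\times$ of $Z$ acts like the factor $\GL_1$ of the Levi quotient, up to a power of $\eps$. By (\ref{satake}), the latter acts residually by a power of $\omega$, which has value $1$ at $p$. As $\alpha_v\not\equiv1$, this orbit contributes nothing.

At a point $\xi$ of the other orbit, $W$ (resp.\ $e_1$) determines a line in $V/\xi$. So this part of $\Pi_n$ is induced from a Borel subgroup of $L$. At each $v$, the orbits of the unipotent radical of $P$ (resp.\ $P'$) are $\Q_p/p^n\Z_p$ (resp.\ $\Q_p\times\Q_p/p^n\Z_p$). The factor $\Q_p/p^n\Z_p$ is an orbit of the unipotent radical of that Borel subgroup. By Lemma \ref{unip}, the limit is therefore parabolically induced from the Borel-ordinary homology of $\GL_2\times\GL_1$, shifted in degree by $0$ (resp.\ $2$).

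The non-Eisenstein Bianchi homology vanishes in degree $0$ and above degree $2$. In degree $2$ it embeds in a projective module, and it is torsion by the argument of Proposition \ref{hida}(iii). So it lies in degree $1$. The residual characters are determined by the character of $Z$ and the central character of $\GL_2\times\GL_1$.
\end{proof}

\section{Local--Global Compatibility}\label{lgc}
We next relate the action of $L$ on $M^!_i$ to Galois representations. The aim is to show that the vanishing of the Selmer group forces these modules to be built from principal series.

\subsection{Representations of $\GL_2(\Q_p)$}
Let $M$ be the dual of an admissible smooth representation of a product of copies of $\GL_2(\Q_p)$ and $\Q_p^\times$. We use the following results of Pa\v{s}k\={u}nas \cite{Pas,PT}. See \cite[\S3]{Pan} for products; since $p$ is odd, one reduces to a fixed central character by twisting.
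\begin{itemize}
\item[(P1)] $M$ is a finite direct sum over blocks. A block gives a residual determinant of $G_{\Q_p}$, of dimension $2$ or $1$, for each factor. The completed tensor product $R$ of their deformation rings acts functorially, and there is an exact faithful $R$-linear functor from such $M$ to finitely generated $R$-modules.
\item[(P2)] Let $\tau$ be an irreducible algebraic representation of the maximal compact subgroup. Take an eigenvector for the spherical Hecke algebra in $\mathrm{Hom}(\tau,\mathrm{Hom}_{\mathrm{cts}}(M,\OO[1/p]))$. Then $R$ acts on it through the crystalline representations whose weights are given by $\tau$ and whose Frobenius polynomials are the Hecke polynomials. (This uses \cite{BB,BE}.)
\item[(P3)] A block of $\GL_2(\Q_p)$ is \emph{generic} if its determinant is a sum of two characters whose ratio is not $1$ or $\omega^{\pm1}$. It then has two irreducible objects, both principal series. Its objects correspond to pairs of $R$-modules with maps in both directions whose composites are $\mathsf t$, a generator of the reducibility ideal. Those with one module zero are the duals of parabolically induced representations \cite[\S\S7--8]{Pas}.
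\end{itemize}

\begin{lem}\label{codim}
Suppose that $M$ lies in generic blocks of $L$, and that $\mathsf t_\pp$ and $\mathsf t_{\bar\pp}$ are nilpotent on $M$. Then $M$ has a finite filtration by duals of representations induced from $T$. If the ordinary part of $M^\vee$ is cotorsion over $\OO[[T(\OO_p)]]$, then $M$ has codimension at least $3$ over $\Omega$.
\end{lem}
\begin{proof}
Filter by the images of the maps in (P3). On the graded pieces these maps vanish, so the pieces are sums of duals of induced representations.

The ring $R/(\mathsf t_\pp,\mathsf t_{\bar\pp})$ is the deformation ring of a character of $T$, in four ways according to the orderings. Take a non-zero-divisor of $\OO[[T(\OO_p)]]$ killing the ordinary part, and let $f\in R$ lift the product of its four images. Suppose that $f$ is not nilpotent on $M$, and localise at a minimal prime of the support that does not contain $f$. There $M$ has a simple quotient. So $M$ has a map, non-zero at that prime, to the dual of an induced representation. This contradicts the adjunction between induction and ordinary parts. Hence all the inducing representations are cotorsion. As $\dim L=10$, $\dim T=6$, and induction adds $2$ to the dimension, the lemma follows.
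\end{proof}

\subsection{Degree Shifting}
\begin{prop}\label{LG}
Let $i\in\{2,3,4\}$, and let $\qq\not\ni p$ be a prime of $\TT\widehat\otimes R$ in the support of $M_i^!$. Let $r$ be the associated semisimple representation of $G_{K,S}$. For $v|p$, let $d_v$ and $\psi_v$ be the determinant and character given by $\GL_2(K_v)$ and by $Z$, twisted by suitable powers of $\eps$. Write $P_v(g,X)$ for the characteristic polynomial of $d_v$. Then, for $g,g'\in G_{K_v}$,
\begin{equation}\label{ident}
\det(X-r(g))=P_v(g,X)(X-\psi_v(g)),\qquad P_v(g,r(g))\,(r(g')-\psi_v(g'))=0.
\end{equation}
\end{prop}
\begin{proof}
Let $\widetilde G$ be the quasi-split unitary group $\mathrm U(3,3)$ for $K/\Q$. Then $\widetilde G(\Q_p)=\GL_6(\Q_p)$, its Shimura variety has complex dimension $9$, and $G$ is the Levi quotient of its Siegel parabolic subgroup $\widetilde P$.

\emph{Step 1: twisting.} By (H3), choose a split prime $l\equiv1\bmod p$ outside $S$ such that, at both primes above $l$, Frobenius has distinct eigenvalues on $\bar\rho\oplus\bar\chi_0$. Let $\nu$ be the composite of the norm with a Dirichlet character of order prime to $p$, unramified at $pl$, whose values at $p$ and $l$ have large order. Twist by $\nu\circ\det$, which shrinks $U$ by an index prime to $p$. The Satake map to $\widetilde G$ then sends $r$ to
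\[\tilde r=r\nu\oplus(r\nu)^{c,\vee}\eps^{-5}.\]
The six residual eigenvalues at $l$ are distinct. Localise the homology of $\widetilde G$ at this residual system. By \cite{CS} and \cite[Theorem 1.3]{Kos}, homology then vanishes below degree $9$, and Borel--Moore homology vanishes above degree $9$, at every level at $p$.

\emph{Step 2: the boundary.} At $p$, the group $\widetilde P$ stabilises a $3$-dimensional subspace $A\subset\Q_p^6$, with quotient $A'$. The group $Q$ determines two-step filtrations of $A$ and $A'$. Their graded dimensions are $(1,2)$ and $(2,1)$, or $(2,1)$ and $(1,2)$, according to the two identifications of the Levi quotient with $G$.

A shuffle of the graded pieces gives a flag in $\Q_p^6$. Its stabiliser $\widetilde Q$ has Levi quotient $\widetilde L\cong L$. Let $\ell$ be the dimension of the orbit of this flag under $\mathrm{Hom}(A',A)$. It is the sum of $\dim a'\dim a$ over the pairs in which a piece $a'$ of $A'$ precedes a piece $a$ of $A$. The first identification gives $\ell\in\{0,4,6,8,9\}$, and the second gives $\ell\in\{0,1,3,5,9\}$. So we can choose $\ell=8-i$.

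Define $\widetilde\Pi_n$ using $\widetilde Q$, and put $\widetilde M=\varprojlim H_9^{\BM}(\widetilde G,\widetilde\Pi_n)$, at a tame level that is decomposed along $\widetilde P$ with Levi part $U$. By Step 1, $\widetilde M$ is the top homology of a perfect complex, so it embeds in the top term. Also by Step 1, it surjects onto the homology of the boundary in degree $8$. The stratum of $\widetilde P$ is open in the boundary. Hence the image of its homology in its Borel--Moore homology, in degree $8$, is a subquotient of $\widetilde M$.

Filter $\widetilde\Pi_n$ by open unions $O$ of $\widetilde P$-orbits on the flag variety. The cosets $g\widetilde J_n$ whose image in the flag variety lies in $O$ span a $\widetilde P$-stable direct summand of $C_c(\widetilde G_p/\widetilde J_n)$. This summand is preserved by $U_p$, and its direct limit is the filtration step for $O$. So the filtration gives short exact sequences on both kinds of homology of the stratum.

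By Lemma \ref{unip}, the orbit of the chosen flag contributes the homology of $G$ with coefficients in $\Pi_n$, shifted by $\ell$. The action of $\widetilde L$ is twisted by powers of $\eps\circ\det$ on its blocks. Thus the corresponding twist of $M_i^!$ is a subquotient of $\widetilde M$, compatibly with $\widetilde L$ and the Hecke operators.

\emph{Step 3: classical points.} Consider algebraic representations $\tau$ of $\widetilde L$ satisfying three conditions. The highest weight is regular dominant for $\widetilde G$; the gaps between the four blocks are very large; and the positive differences of the infinitesimal character are all distinct.

No non-zero element of $\OO[[\widetilde L_0]]$ kills all these $\tau$. Indeed, twisting the blocks by large powers of $\det^{(p-1)p^n}$ does not change $\tau$ modulo $p^n$. Such twists achieve all three conditions when the two symmetric powers in $\tau$ are positive and distinct. Finitely many symmetric powers may be discarded from either factor, since they are killed by $(u-1)^n$ for a non-trivial unipotent element $u$, and this is not a zero-divisor. The claim now follows from the density of polynomial functions.

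Consequently $\widetilde M$ embeds in a product of copies of the ordinary parts of the rational groups $H_9^{\BM}$ with these algebraic coefficients, at parahoric level. As the weight is regular, each such group is a sum of representations induced from cusp forms on Levi subgroups \cite[Theorem 19]{Fra}. By purity and the third condition, no factor $\GL_2$ or $\GL_3$ occurs.

By ordinarity and the second condition, the Satake parameters at $p$ in different blocks have very different slopes. So the representations are unramified at $p$, and the Hecke operators act semisimply on the ordinary part. By \cite[Theorem 2.3.3]{ACC} and class field theory, each system has a Galois representation that is crystalline at $\pp$, with the expected weights and Frobenius polynomial. Weak admissibility gives it a four-step increasing filtration. By (P2), the graded pieces have the determinants through which $R$ acts, up to fixed powers of $\eps$.

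Let $P_1,\dots,P_4$ be the characteristic polynomials of these twisted determinants. At every such classical point, the characteristic polynomial of $g\in G_{K_\pp}$ is $\prod_jP_j(g,X)$, and
\[\mathrm{tr}\big(h\,P_1(g_1,g_1)\cdots P_4(g_4,g_4)\big)=0\qquad(h\in G_K,\ g_j\in G_{K_\pp}).\]
The closed algebra generated by $R$ and the Hecke operators on $\widetilde M$ embeds in the product over these points. So it carries a determinant satisfying both identities \cite{Che}. They specialise to $\qq$. As $\tilde r$ is semisimple in characteristic zero, the product $P_1(g_1,g_1)\cdots P_4(g_4,g_4)$ vanishes on $\tilde r$.

\emph{Step 4: separation.} Let $g_0\in G_{K_\pp}$ correspond to $p$. The twist multiplies its eigenvalues by $\nu(g_0)$ on $r\nu$ and on the two blocks coming from $\pp$. It multiplies them by $\nu(g_0)^{-1}$ on the other summand and the other two blocks. Since $\nu(g_0)$ has large order, these two sets of eigenvalues are residually disjoint. This gives the first identity in (\ref{ident}).

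For the second, restrict to $r\nu$ and take $g_j=g_0$ for the two other blocks. Their factors are invertible, and they preserve the span of the images of the operators $r(g')-\psi_\pp(g')$. So they may be omitted. The other summand gives the result at $\bar\pp$ after dualising.
\end{proof}

\subsection{Reducibility}
\begin{prop}\label{red}
Suppose that $\Sel_S(\lambda_0)=0$, and let $i\in\{2,3,4\}$. There is an $f\in\TT$ with $x(f)\neq0$ such that $fM_i^{\BM}$ lies in generic blocks and $\mathsf t_\pp,\mathsf t_{\bar\pp}$ are nilpotent on it.
\end{prop}
\begin{proof}
By (\ref{les}) and Proposition \ref{bdry}, it suffices to treat $M_i^!$. Let $\qq$ be a prime in its support whose restriction to $\TT$ is contained in $\ker x$. We must show that the block of $\qq$ is generic and that $\mathsf t_v\in\qq$.

By (\ref{ident}), the domain $A=(\TT\widehat\otimes R)/\qq$ is a quotient of $\TT$, so $x$ is a point of $A$. Comparing residual values at $p$ shows that $\psi_v$ specialises to $\rho_v^-$, and $d_v$ to $\rho_v^++\chi_0$. So the block is generic. Also $\psi_v$ is not a constituent of $d_v$, so (\ref{ident}) shows that $\psi_v$ is a quotient of $r|_{G_{K_v}}$.

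Suppose that $r$ is irreducible. Choose a discrete valuation ring mapping to $\mathrm{Spec}\,A$, with closed point above $x$ and generic point outside the reducible locus. Ribet's lemma gives a lattice whose reduction is a non-split continuous extension
\[0\to\rho\to r_0\to\chi_0\to0\]
(see \cite[\S1.5]{BC}). This still has $\rho_v^-$ as a quotient at $v$, so its pushout along $\rho\to\rho_v^-$ splits. As $\rho\chi_0^{-1}=\rho\eps\lambda_0$, we obtain a non-zero element of $\Sel_S(\lambda_0)$, which is a contradiction.

So $r$ has a character lifting $\bar\chi_0$ as a summand. That character is a constituent of $d_v$, whence $\mathsf t_v\in\qq$.
\end{proof}

\section{A Vanishing Theorem}
We now show that $M'$ vanishes at $x$. The main point is that the modular symbols of Ash and Rudolph \cite{AR} for $\GL_3/K$, with values in measures, all come from the boundary. This would be false over $\Q$.

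\subsection{Modular Symbols for $\GL_3$}
The module $\St(V)$ is generated by alternating symbols $[v_1,v_2,v_3]$, with $v_j\in\PP^2(K)$. These vanish on collinear triples and satisfy $\sum_j(-1)^j[v_0,\dots,\widehat{v_j},\dots,v_3]=0$. We think of them as triangles. A point $\xi=(\xi_\pp,\xi_{\bar\pp})$ of $\PP^2(K_p)$ \emph{meets} a side or a vertex if at least one of its two components lies on it.

\begin{prop}\label{AR}
Let $\sigma$ be a unitary Banach representation of $L$ that is a finite successive extension of principal series. Suppose that no eigenvalue of $p\in Z$ on $\sigma$ is a root of unity. Then every continuous $L$-equivariant map $M_2^{\BM}\to\sigma^*$ factors through $M_1(P)$.
\end{prop}
\begin{proof}
Put $\mathbb D=(\Ind_Q^{G_p}\sigma)^*$. Its elements have supports and germs on $\PP^2(K_p)$. The given map is a bounded $G(K)$-equivariant symbol $\Psi(F,g)\in\mathbb D$, for $F\in\St(V)$ and $g\in G(\A^p)/U$. We usually fix $g$ and omit it. Since there is no $p$-adic Haar measure, we have:
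\begin{itemize}
\item[($*$)] If an element of $\mathbb D$ is invariant near $\xi$ under an open subgroup of a unipotent subgroup $\Q_p\subset G_p$ that moves $\xi$, then it vanishes near $\xi$.
\end{itemize}
Let $F=[v_1,v_2,v_3]$.

\emph{Step 1: $\Psi(F)$ vanishes near any $\xi$ that meets no side.} Let $H_j\cong\SL_2$ be the group that fixes the vector $v_j$ and acts on the opposite side $W_j$. Varying the two vertices in $W_j$ gives a Bianchi modular symbol for a congruence subgroup $\Gamma_j\subset H_j(K)$. We may assume that its closure $\bar\Gamma_j\subset H_j(K_p)$ is uniform.

The module $\St(W_j)\otimes_{\Gamma_j}\OO[[\bar\Gamma_j]]$ is the completed Borel--Moore homology of a Bianchi manifold in degree one. It is torsion, because $\SL_2(\mathbb C)$ has no discrete series \cite{CE1,CE2}. So $\Psi(F)$ is torsion over the Iwasawa algebra of every small open subgroup of $H_j(K_p)$. The same is true of its restriction to any compact open set.

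Suppose first that $\sigma$ is a principal series, so that $\mathbb D$ consists of measures on flags $(\xi\subset\Theta)$. The group $H_j(K_p)$ acts simply transitively on the flags with $\xi\not\subset W_j$ and $v_j\not\subset\Theta$ at both primes. Measures on this open orbit are locally torsion-free, so $\Psi(F)$ vanishes there. If $\xi$ meets no side, then each of the two components of $\Theta$ contains at most one vertex. So every flag above $\xi$ lies in one of the three open orbits. The general case follows by induction on the length of $\sigma$.

\emph{Step 2: germs along a side.} We may assume that $W_3=W$. Suppose that $\xi$ meets neither side through $v_3$. Let $n_t$ be the transvection $v_3\mapsto v_3'=v_3+tv_1$, where $t\in K$ is small at $p$ and $n_t$ fixes $g$. Then
\[F-n_tF=\pm[v_2,v_3,v_3'],\]
and no side of this triangle meets a fixed neighbourhood of $\xi$. Such $t$ are dense in a neighbourhood of $0$ in $K_p$. Step 1, and the same argument with $v_2$ in place of $v_1$, show that $\Psi(F)$ is invariant near $\xi$ under an open subgroup of the unipotent radical $N_P(K_p)$.

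By ($*$), it is supported near $\xi$ on $\PP(W)(K_p)$. There $N_P$ acts on the fibre $\sigma^*$ through a maximal unipotent subgroup of $L$. The vectors of $\sigma^*$ fixed by some open subgroup of it form a finite-dimensional space stable under the torus, so they are fixed by the whole subgroup. Thus the germ lies in $\mathbb D_W$, the space of measures on $\PP(W)(K_p)$ with values in these invariants.

For $\xi\in\PP(W)(K_p)$, this germ is independent of $v_3$. Indeed, Step 1 shows that it is unchanged when we move $v_3$ along a line that $\xi$ does not meet, and two such moves connect any two choices. Denote it by $\Psi_\xi[v_1,v_2]$. It is additive in the divisor, $P(K)$-equivariant, and defined whenever $\xi$ meets neither $v_1$ nor $v_2$.

\emph{Step 3: these germs come from the boundary.} Let $\mathbb X$ be the space of bounded functions $G(\A^p)/U\to\mathbb D_W$. Choose a locally constant map $b:\PP(W)(K_p)\to\PP(W)(K)$ such that $\xi$ never meets $b(\xi)$. The germs
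\[\Psi_\xi[b(\xi),\gamma b(\gamma^{-1}\xi)]\]
glue to an element of $\mathbb X$, and give a cocycle in $\gamma\in P(K)$. Its class restricts to zero on $B(K)$, since we have localised at $\mm$. So it is the class of an equivariant symbol $\St(W)\to\mathbb X$, which is a map $M_1(P)\to\sigma^*$. Subtracting the pullback of this map from $\Psi$, we may assume that the cocycle is $\gamma\mapsto\gamma c-c$.

Put $\phi_\xi(v)=\Psi_\xi[b(\xi),v]+c$, for $\xi$ not meeting $v$. Then $\phi(\gamma v)=\gamma\phi(v)$. So, for fixed $g$, $\phi(v)$ is invariant under a lattice in the unipotent stabiliser of $v$ in $\SL(W)$. By ($*$), it vanishes. Hence $\Psi_\xi[v_1,v_2]=\phi_\xi(v_2)-\phi_\xi(v_1)=0$. It remains to show that $\Psi$ is now zero.

\emph{Step 4: the vertices.} We now know that $\Psi(F)$ vanishes near any point that meets at most one side. Suppose that $\xi$ meets no vertex. Subdivide $F$ at a general rational point. Then $\xi$ meets none of the new sides, so $\Psi(F)$ vanishes near $\xi$.

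Next, suppose that $\xi_\pp=v_1$ and $\xi_{\bar\pp}\neq v_1$. For $j=2$ or $3$, the transvections $n_t:v_j\mapsto v_j+tv_1$ move $\xi_{\bar\pp}$. The difference $F-n_tF$ is, up to sign, the triangle with vertices $v_2$, $v_3$ and $v_j+tv_1$. If $\xi_{\bar\pp}$ is not a vertex, then the previous paragraph and ($*$) show that $\Psi(F)$ vanishes near $\xi$. By symmetry, every $\Psi(F)$ is therefore supported at points both of whose components are vertices. Given this, the same argument applies when $\xi_{\bar\pp}$ is $v_2$ or $v_3$.

So $\Psi(F)$ is supported at the three points $(v_j,v_j)$. For suitable $n\geq1$, the element $\diag(p^n,1,1)$ in the basis $v_1,v_2,v_3$ fixes $F$ and $g$. It acts on the component at $v_1$ through $p^n\in Z$. By hypothesis this component vanishes, and similarly so do the other two.
\end{proof}

\subsection{Counting Dimensions}
\begin{thm}\label{vanish}
If $\Sel_S(\lambda_0)=0$, then every $M_i'$ vanishes at $x$.
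\end{thm}
\begin{proof}
We first treat $i\leq2$. The congruence kernel of $\SL_3/K$ has order prime to $p$ \cite{BMS}. So only sums of characters occur in $H_0$ and $H_1$, and $M_0=M_1=0$. By Proposition \ref{bdry},
\[M_2=M_2^!=\ker(M_2^{\BM}\to M_1(P)).\]
Suppose that this does not vanish at $x$. As in the proof of Proposition \ref{red}, its support contains a maximal ideal $\mathfrak a$ of $(\TT\widehat\otimes R)[1/p]$ above $x$. By (P1) and the Artin--Rees lemma, $M_2$ has non-zero image in $\sigma^*=M_2^{\BM}[1/p]/\mathfrak a^n$ for large $n$.

By Proposition \ref{red} and Lemma \ref{codim}, $\sigma$ is a finite extension of principal series, these being irreducible in a generic block. The eigenvalue of $p\in Z$ is $(\alpha_\pp\alpha_{\bar\pp})^{-1}$, which is not a root of unity. This contradicts Proposition \ref{AR}. So $M_i$, and hence $M'_i$, vanishes at $x$ for $i\leq2$.

Now work modulo the modules that vanish at $x$, and suppose that some $M_i'$ is non-zero. Let $c$ be the least codimension of any $M_i'$, and let $i$ attain it. The ring $\Omega$ is Auslander regular. So $\mathrm{Ext}^c_\Omega(M_i',\Omega)$ has codimension $c$, the groups $\mathrm{Ext}^j$ vanish for $j<c$, and they have codimension at least $j$ for $j>c$. By Proposition \ref{hida}(i), $M'_{8-i-c}$ also has codimension $c$. Both $i$ and $8-i-c$ are at least $3$. Hence $c\leq2$, and we may assume that $i\leq4$.

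For $i\geq3$ we have $M_i'=M_i^{\BM}$, by Proposition \ref{bdry}. So $M'_i$ is filtered by duals of induced representations, and these have codimension at least $2$. Therefore $c=2$ and $i=3$. As $3$ is the lowest non-vanishing degree, the Hochschild--Serre spectral sequence identifies the ordinary part of $(M_3')^\vee$ with the dual of the Borel-ordinary homology in degree $3$. This is cotorsion by Proposition \ref{hida}(iii). Lemma \ref{codim} now gives $c\geq3$, a contradiction.
\end{proof}

\section{The $p$-adic $L$-function as a Boundary Value}\label{cycle}
In this section we construct a relation in $H_3(G)$ between a class from $P$ and a class from $P'$, and show that the two classes are $p$-adic $L$-functions.

\begin{ntn}
Let $\theta$ be the restriction of $\lambda_0$ to $\prod\Delta_q$. Let $\lambda$ be the product of $\theta$ and the universal character of the branch $\Lambda_0$ containing $\lambda_0$. Put
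\[\chi=(\lambda\eps)^{-1},\qquad\delta=(\rho^+,\chi\eps,\rho^-\eps^2).\]
Homology with coefficients in $I(\delta)$ means the inverse limit over the finite quotients of $\Lambda_0$. It is finitely generated over $\Lambda_0$. A subscript $x$ denotes localisation at the point $(x,\lambda_0)$.
\end{ntn}

\subsection{The Boundary in Degree Three}
At each $v|p$, the group $P$ has three orbits on flags $(\xi\subset\Theta)$. By Lemma \ref{unip}, they contribute to the homology of $N_P$ in degrees $0$, $1$ and $2$. The factor $\GL(V/W)$ acts on these through $\delta_1$, $\delta_2$ and $\delta_3$, up to powers of $\eps$. As in Proposition \ref{bdry}, only the middle orbit survives localisation at $\mm$.

This orbit is given by $\xi\subset W\neq\Theta$. Its $N_P$-orbits are torsors under $\mathrm{Hom}(V/W,W/\xi)$, and they are parametrised by $\xi\in\PP(W)$. By Lemma \ref{unip}(ii), the two primes together contribute, in degree $2$, the representation
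\[\big(I(\delta_\pi)\otimes\eps\circ\det\big)\otimes\chi\quad\text{of}\quad\GL(W)\times\GL(V/W).\]
For $P'$, the middle orbit is given by $\xi\neq\langle e_1\rangle\subset\Theta$. The unipotent orbits are torsors under $\mathrm{Hom}(\Theta/e_1,e_1)$, and we obtain
\[\chi\eps^2\otimes I(\delta_\pi)\quad\text{of}\quad\GL(e_1)\times\GL(V/e_1).\]

So $H_3(P,I(\delta))$ is the localisation of a finite sum of tensor products of (\ref{sym}), twisted by $\eps$, with group rings of ray class groups over $\Lambda_0$. Hence $H_3(P,I(\delta))_x$ is free over the local ring of $\Lambda_0$ at $\lambda_0$. Its dual is spanned by the composites of $\langle\ ,\ \rangle$ with the Levi-equivariant maps
\[\mu:C_c(G(\A^p)/U)_{N_P}\longrightarrow(\pi^p\otimes\eps\circ\det)\otimes\chi.\]
The same holds for $P'$, with maps $\mu'$ to $\chi\eps^2\otimes\pi^p$.

\subsection{The Bianchi Cycle}
Let $H=\GL_2$ act on $\langle e_1,e_3\rangle$ and fix $e_2$. Let $B_H=T_HN_H$ be its upper triangular subgroup, and put $\eta=\chi\eps\circ\det$.

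The open $H$-orbit on flags consists of the pairs $\xi=\langle v+e_2\rangle$, $\Theta=\ker(\phi-e_2^*)$, where $v\in\langle e_1,e_3\rangle$ and $\phi$ is a linear form on this plane with $\phi(v)=1$. The stabiliser of such a flag acts on the fibre of $I(\delta)$ by $\delta_2\circ\det=\eta$. So there is a section $\varphi$ with unit values, supported on the flags with $v$ and $\phi$ integral, on which $H(\OO_p)$ acts by $\eta$.

Put $U_H=(U\cap H(\A^p))H(\OO_p)$. We have $H(K)$-equivariant maps
\begin{align*}
C_c(H(\A_f)/U_H)&\longrightarrow\mathcal F(I(\delta)),&1_{hU_H}&\longmapsto\eta(h)^{-1}h(1_U\otimes\varphi),\\
\St(K^2)&\longrightarrow\St(V),&[r,s]&\longmapsto[r,e_2,s].
\end{align*}
The fundamental class of the Bianchi manifold lies in $H_2(H(K),\St(K^2)\otimes C_c(H(\A_f)/U_H))$, so it maps to $H_4^{\BM}(G,I(\delta))$. Let $(z,z')\in H_3(P,I(\delta))\oplus H_3(P',I(\delta))$ be the boundary of its image.

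\begin{prop}\label{values}
Every functional $\mu$ takes $z$ to a multiple of $\LL_\Sigma(\lambda)$ in $\Lambda_0[1/p]$. Some functional $\mu'$ takes $z'$ to a unit multiple of $\LL_\Sigma(\lambda\eps)$.
\end{prop}
\begin{proof}
The residue of $[r,e_2,s]$ along the side $\langle e_1,e_3\rangle$, or at the vertex $e_2$, is $[r,s]$. These terms are images of the fundamental class under maps that commute with the Hecke operators of $\GL_2$, up to the twist by $\eta$. The fundamental class is Eisenstein, so they vanish at $\mm$.

The other residues depend on $r$ and $s$ separately. So they factor through the boundary of the fundamental class, which is the sum of the cusp tori. Thus $z$ is, up to sign, the product of $[e_1,e_2]$ with the image of this sum under $H_2(N_H)\to H_2(N_P)$. The same holds for $z'$, with $[e_3,e_2]$ and $N_{P'}$.

The cusps are represented by elements $th$. Here $h$ runs over $B_H(\OO_S)\backslash H(\OO_S)/U_H$, where $\OO_S$ is the product of the local rings at the tame primes of $S$, and $t=\diag(a,1,c)$ runs over a pair of ray class groups. Up to a unit depending only on $h$, the cusp $th$ contributes
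\[\eta(t)^{-1}\eps(a/c)^{-1}\ 1_{thU}\otimes[N_H(\OO_p)]\otimes\varphi.\]
The factor $\eps(a/c)^{-1}$ is the relative covolume of the lattice of the cusp. The total character is $\chi^{-1}\eps^{-2}(a)\,\chi^{-1}(c)$.

We compute the image of $[N_H(\OO_p)]\otimes\varphi$ by restricting to the middle orbit. For $P$, the support of $\varphi$ meets this orbit in
\[v=ue_1,\qquad\phi=u^{-1}e_1^*+be_3^*,\qquad u\in\OO_p^\times,\ b\in\OO_p.\]
For fixed $u$, this is a single free orbit of $N_H(\OO_p)$, so it gives the generator in Lemma \ref{unip}(ii). The image is therefore a unit-valued section in $I(\delta_\pi)$ supported on $\OO_p^\times$. The torus $T_H(\OO_p)$ acts on $[N_H(\OO_p)]\otimes\varphi$ by $\chi\eps^2(a)\chi(c)$. So this section is a unit multiple of $\varphi_\lambda$.

On $(\pi^p\otimes\eps\circ\det)\otimes\chi$, the element $t$ acts as $\eps(a)\chi(c)\,\diag(a,1)$. So the summand is independent of $c$, and the sum over $a$ has character $(\chi\eps)^{-1}=\lambda$. Hence $\mu(z)$ is a sum of terms $\LL(w,\lambda)$, one for each $h$, and Lemma \ref{Lprops}(ii) applies.

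For $P'$, the support meets the middle orbit in $v=ue_3+be_1$, $\phi=u^{-1}e_3^*$, and we obtain a unit multiple of $\varphi_{\lambda\eps}$. In the basis $e_3,e_2$ of $V/e_1$, the element $t$ acts as $\chi\eps^2(a)\,\diag(c,1)$. So now $a$ drops out, and the sum over $c$ has character $\chi^{-1}=\lambda\eps$. Take $\mu'$ to be supported on $P'(\A^p)U$, with $\mu'(1_U)=w_\Sigma$. Then only $h=1$ contributes, and we get a unit multiple of $\LL(w_\Sigma,\lambda\eps)$.
\end{proof}

\begin{thm}\label{ratio}
If $\Sel_S(\lambda_0)=0$, then $\LL_\Sigma(\lambda)$ divides $\LL_\Sigma(\lambda\eps)$ in the local ring of $\Lambda_0$ at $\lambda_0$.
\end{thm}
\begin{proof}
By Theorem \ref{vanish} and Proposition \ref{hida}(ii), the map $H_3(P',I(\delta))_x\to H_3(G,I(\delta))_x$ is an isomorphism. The images of $z$ and $z'$ in the target add up to zero. So $z'$ is the image of $z$ under a linear map, and the theorem follows from Proposition \ref{values}.
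\end{proof}

\subsection{Summary}
Only the following consequence of the last four sections will be needed. Put
\[\DD_\Sigma(\lambda)=D_\Sigma(\lambda)\prod_{v\in S\smallsetminus\Sigma,\ v\nmid p}E_v(\lambda)E_v(\lambda^{-1}).\]

\begin{cor}\label{shift}
Let $\lambda$ be a $\overline\Q_p$-valued point of $\Lambda_\Sigma$ that is ramified at every $q\in\Sigma$. If $\LL_\Sigma(\lambda)=0$ and $\DD_\Sigma(\lambda)\neq0$, then $\LL_\Sigma(\lambda\eps)=\LL_\Sigma(\lambda\eps^{-1})=0$.
\end{cor}
\begin{proof}
Apply Theorem \ref{ratio} to $\lambda$ and to $\lambda^{-1}$, using (S3) and Lemma \ref{Lprops}(ii).
\end{proof}

\section{Auxiliary Primes}
We now let the primes in $\Sigma$ vary, so that the groups $\Delta_q$ become copies of $\Z_p$ in the limit.

\subsection{Definitions}
Write the pro-$p$ part of $\mathcal G$ as $\Gamma_a\times\Gamma_c$, where $\Gamma_a=\ker\eps$. Choose generators $\gamma_a=1+X_a$ and $\gamma_c=1+X_c$. Fix a non-principal ultrafilter on the integers $N\geq1$. All limits in $N$ are taken along it, and $\mathbf G$ denotes the ultrapower of $G_K$.

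From now on, $\Sigma$ is a finite list of \emph{sequences} $q=(q_N)$ of primes with $Nq_N\to1$ in $\Z_p$, and $\Sigma_N$ is the corresponding set of primes. Choosing generators $1+y_q$ of the groups $\Delta_{q_N}$ makes each $\Lambda_{\Sigma_N}$ a quotient of
\[R_\Sigma=\Lambda[[y_q:q\in\Sigma]]=\OO[[\mathcal G\times\Z_p^\Sigma]].\]
Each branch of $R_\Sigma$ is a compact regular local ring. Lifting and taking limits, we obtain elements $\LL_\Sigma,D_\Sigma,\DD_\Sigma\in R_\Sigma$ and a complex $C_\Sigma$, given by a square matrix. We also obtain a surjection $\mathbf G\to\mathcal G\times\Z_p^\Sigma$. Maps between the complexes pass to the limit in the same way.

\begin{dfn}
A sequence $q$ is \emph{admissible} for $\Sigma$ if $g=(\mathrm{Frob}_{q_N})\in\mathbf G$ satisfies the following:
\begin{itemize}
\item[(i)] $\rho(g)$ is unipotent and non-trivial modulo $\varpi$, and $\rho^c(g)=-1$;
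\item[(ii)] the image $s$ of $g$ lies in $\Gamma_a\times\Z_p^\Sigma$, is not a $p$-th power, and has non-trivial first component.
\end{itemize}
We write $\Sigma q$ for the extended list, $y=y_q$, and $\kappa=s-1$. We only consider lists built by successively adding admissible sequences.
\end{dfn}

The element $\kappa$ is prime on each branch. By Lemma \ref{Lprops}(i) and (S2), we have, up to units,
\begin{equation}\label{euler}
\LL_{\Sigma q}|_{y=0}=\kappa^2\LL_\Sigma,\qquad D_{\Sigma q}|_{y=0}=\kappa^2D_\Sigma.
\end{equation}
So $\LL_\Sigma$ is non-zero on each branch. The factors $E_{\bar q}$ are units, since $\rho^c(g)=-1$. For $v\in S_0$, the factor $E_v$ is non-zero on the line where $X_a$ and all the $y_q$ vanish. Hence a prime factor of $\DD_{\Sigma q}$ that lies in $(y,\kappa)$ divides $D_{\Sigma q}$.

If $|\Sigma|\geq2$, then $s$ can be chosen so that $\kappa$ avoids any finite set of primes of height at most $2$. Indeed, the $s$ with $s-1$ in such a prime form a closed subgroup of rank at most $2$. We call such an $s$ \emph{general}.

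\subsection{Choosing the Primes}
A \emph{point} is a continuous map $z$ from $R_\Sigma$ to the integers of a local field $F$ of either characteristic. The \emph{corank} at a point, or at a prime, is that of the matrix $C_\Sigma$ over the residue field.

By compactness, classes in $H^1(C_\Sigma\otimes F)$ are represented by cocycles $\mathbf G\to\sT\otimes F(z)$. Classes for the dual complex are represented by cocycles in $\sT\otimes F(z^{-1})$. The kernels of these maps to $H^1(\mathbf G,-)$ come from local groups $H^0$. These are supported on the closed sets $y_q=E_q=0$ for $q\in\Sigma$, and on proper closed subsets of $\varpi=0$ for $v\in S_0$. So both maps are injective outside a closed set of codimension two. We only use points outside this set.

Suppose that $z(\kappa)=0$. Evaluation at $g$ then gives linear forms $\mathrm{loc}$ on classes and $\mathrm{loc}^*$ on dual classes, with values in the line $(\sT\otimes F)/(g-1)$.

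\begin{lem}\label{local}
Suppose that $z(\kappa)=0$ and that the corank at $z$ is $r\geq1$.
\begin{itemize}
\item[(a)] If $\mathrm{loc}^*=0$, then $C_{\Sigma q}$ has corank $r+1$ at $(z,0)$.
\item[(b)] If $\mathrm{loc}$ and $\mathrm{loc}^*$ are both non-zero, then near $(z,0)$ the complex $C_{\Sigma q}$ is an $r\times r$ matrix vanishing at $(z,0)$. It has an entry $f\in(y,\kappa)$ with $(\partial f/\partial y)(z,0)\neq0$.
\end{itemize}
\end{lem}
\begin{proof}
The cone of $C_\Sigma\to C_{\Sigma q}/y$ is given by $g-1$ on $\sT\otimes R_\Sigma$, in degrees $1$ and $2$. At $z$ it has one-dimensional $H^1$, and the connecting map is dual to $\mathrm{loc}^*$. This gives (a). In case (b), it shows that the two complexes have the same $H^1$ at $z$.

Take a minimal model $C^1\to C^2$ of $C_{\Sigma q}$ at $(z,0)$. The local cohomology at $q$ converges to the Koszul complex of $(y,g-1)$, which is quasi-isomorphic to that of $(y,\kappa^2)$ on $R_{\Sigma q}$. The restriction map is surjective on $H^2$, by duality and the irreducibility of $\bar\rho$. So in a suitable basis, one row of the matrix is $yu+\kappa^2u'$, where $(u,u')$ is the restriction map on $C^1$. At $(z,0)$, the form $u$ is $\mathrm{loc}$, so it is non-zero.
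\end{proof}

\begin{lem}\label{cheb}
Fix $s$ as in (ii). Let $\mathcal A$ and $\mathcal B$ be finite sets of characteristic zero points of positive corank at which $\kappa$ vanishes. Suppose that, for $z\in\mathcal A$ and $z'\in\mathcal B$, no $\Q_p$-conjugate of $\log z(\gamma_c)$ equals $\pm\log z'(\gamma_c)$. Then there is an admissible $q$ with this $s$ for which case (a) holds on $\mathcal A$ and case (b) holds on $\mathcal B$. The same is true if $\mathcal A$ is empty and $\mathcal B$ is one point of characteristic $p$.
\end{lem}
\begin{proof}
Choose a basis of the dual classes at each point of $\mathcal A$. At each point of $\mathcal B$, choose one non-zero class and one non-zero dual class. Let $\mathcal J$ be the closure of the image of $\mathbf G$ under $\rho$, $\rho^c$, the map to $\mathcal G\times\Z_p^\Sigma$, and all these cocycles. Let $\mathcal N\subset\mathcal J$ be the kernel of the first three maps. By the Chebotarev density theorem at each level $N$, every element of $\mathcal J$ is the Frobenius element of a sequence of new degree one primes.

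Twist $\rho$ by the square root of the pro-$p$ part of $\eps$, obtaining $\rho_0$. The image of $G_{K(\mu_p)}$ under $(\rho_0,\rho_0^c)$ lies between $\SL_2(\Z_p)^2$ and $\SL_2(\OO)^2$. It has no quotient of order $p$, by Dickson's classification and because $\mathfrak{sl}_2(\mathbb F_p)$ has no trivial constituent. So it is independent of $\Gamma_a\times\Gamma_c\times\Z_p^\Sigma$.

In particular, $\mathcal J$ contains an element $\iota$ above $(-1,1,1)$. This is central in $\mathcal J/\mathcal N$ and acts on the coefficient modules as $-1$. So each cocycle is non-zero on $\mathcal N$, and by irreducibility its values there span $\sT\otimes F$.

There is also an element above $\gamma_c$ on which $\rho_0$ and $\rho_0^c$ are trivial. It acts on $\sT\otimes F(z^{\pm1})$ by the scalar $\eps(\gamma_c)^{1/2}z(\gamma_c)^{\pm1}$. By hypothesis, some polynomial in it over $\Z_p$ kills the modules for $\mathcal A$ and is invertible on those for $\mathcal B$. So the cocycles for $\mathcal B$ still span on the subgroup $\mathcal N_0\subset\mathcal N$ where those for $\mathcal A$ vanish.

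Choose $g_0\in\mathcal J$ above $s^{1/2}$, with $\rho(g_0)=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\rho^c(g_0)$ of order $4$. Put $g_1=g_0\iota g_0\iota^{-1}$, which is admissible. Normalise each cocycle $b$ by $b(\iota)=0$. Then $b(g_1)=(1-\rho(g_0))b(g_0)$, so every localisation at $g_1$ vanishes.

Now take $g=g_1n$ with $n\in\mathcal N_0$. Case (a) still holds on $\mathcal A$, and each cocycle for $\mathcal B$ excludes a proper closed subgroup of $\mathcal N_0$. In characteristic zero these subgroups have infinite index. In characteristic $p$ there are only two of them. In either case they do not cover $\mathcal N_0$.
\end{proof}

\subsection{Zeros in the Limit}
Corollary \ref{shift} concerns only the points at which each $1+y_q$ is a non-trivial root of unity. We call these \emph{torsion points}. Not every divisor contains one, so we need a criterion.

List the variables as $y_1,\dots,y_m$, with the most recently added first, and order the monomials in them lexicographically. Call a prime element $\fF$ of a branch \emph{visible} if it is non-zero modulo $\varpi$ and the coefficient of its lowest monomial modulo $\varpi$ is a non-unit of $(\OO/\varpi)[[X_a,X_c]]$.

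\begin{lem}\label{visible}
Let $\fF$ be visible, let $f\notin(\fF)$, and let $f'\neq0$. Then $\fF$ vanishes at a torsion point $z$ such that $f(z)\neq0$ and $f'$ does not vanish identically on the fibre $y=y(z)$.
\end{lem}
\begin{proof}
For large $n$, put $u_0=\varpi/y_1^n$, $u_j=y_j/y_{j+1}^n$ for $0<j<m$, and $u_m=y_m$. Let
\[\OO'=\OO[[u_0,\dots,u_m]]/(\varpi-u_0y_1^n),\]
a regular local ring. In $\OO'[[X_a,X_c]]$, the element $\fF$ is its lowest monomial times a series whose reduction is the lowest coefficient. After a change of the variables $X_a,X_c$, that series is a unit times a Weierstrass polynomial $\fF'$ of positive degree.

The ring $\OO'[[X_a,X_c]]$ is a completed local ring of a birational model of the branch, and the model is an isomorphism where $\prod y_j\neq0$. So it is flat over the branch after inverting the $y_j$. Hence $\fF'$ and $f$ are coprime, and their resultant is non-zero.

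Roots of unity of rapidly increasing orders give points of $\OO'$ with $v(u_0)\gg v(u_1)\gg\dots\gg v(u_m)$. Any given non-zero element of $\OO'$ is non-zero at all such points that are extreme enough, because one monomial dominates. Choose one at which neither the resultant nor $f'$ vanishes identically, and take a zero of $\fF'$ at which the resultant is non-zero.
\end{proof}

Write $\eps^j\fF$ for the prime whose zero set is that of $\fF$ multiplied by $\eps^j$. It is visible if $\fF$ is. The ideal $(y,\kappa)$, taken on all branches, is stable under these translations.

\begin{prop}\label{chain}
\begin{itemize}
\item[(i)] If a visible prime $\fF$ divides $\LL_\Sigma$ but not $\DD_\Sigma$, then $\eps\fF$ and $\eps^{-1}\fF$ divide $\LL_\Sigma$.
\item[(ii)] Suppose that $\kappa$ divides $\LL_\Sigma$ on no branch. Let $\fF\in(y,\kappa)$ be a visible prime dividing $\LL_{\Sigma q}$. Then some translate $\eps^j\fF$ divides $D_{\Sigma q}$.
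\end{itemize}
\end{prop}
\begin{proof}
(i) Suppose that $\eps^{\pm1}\fF\nmid\LL_\Sigma$. By Lemma \ref{visible}, choose a torsion zero $z$ of $\fF$ with $\DD_\Sigma(z)\LL_\Sigma(z\eps^{\pm1})\neq0$, such that $\LL_\Sigma$ is non-zero on its fibre. On that fibre, the $\LL_{\Sigma_N}$ converge to $\LL_\Sigma$ uniformly on closed polydiscs. By Weierstrass preparation, they have zeros $z_N\to z$. Then $\DD_{\Sigma_N}(z_N)\neq0$, so $\LL_{\Sigma_N}(z_N\eps^{\pm1})=0$ by Corollary \ref{shift}. Passing to the limit gives a contradiction.

(ii) Suppose not. Then no translate divides $\DD_{\Sigma q}$, so by (i) every translate divides $\LL_{\Sigma q}$. There are only finitely many such primes, so $\fF$ is fixed by a power of $\eps$. Its zero set is therefore a union of \emph{lines}, meaning sets on which only $X_c$ varies.

Take any sequence of continuous functions $h_N:\Gamma_c\to\Z_p$. On the branch of $\fF$, integrate $\LL_{(\Sigma q)_N}$ against $h_N$ in the variable $\Gamma_c$. Let $f$ be the limit, a power series not involving $X_c$. We claim that $\fF$ divides $f$.

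If not, choose a torsion zero $z$ of $\fF$ such that $f(z)\neq0$, $\DD_{\Sigma q}(z\eps^j)\neq0$ for $0\leq j<p-1$, and $\LL_{\Sigma q}$ is non-zero on its fibre. The function $\DD_{\Sigma q}$ has finitely many zeros on the lines through the points $z\eps^j$. So, moving $z$ along its line, we may assume that $\DD_{\Sigma q}$ has no zero on the compact closure of $z\eps^{\Z}$. Choose zeros $z_N\to z$ as in (i). Then $\DD_{(\Sigma q)_N}$ has no zero on $z_N\eps^\Z$. By Corollary \ref{shift}, $\LL_{(\Sigma q)_N}$ vanishes on this orbit, and hence on the line through $z_N$. So its integral against $h_N$ vanishes at $z_N$, and $f(z)=0$. This proves the claim, and so $f\in(y,\kappa)$.

We now use that $q_N$ does not split completely in the cyclotomic extension. Write $\sigma_{q_N}=\gamma_c^{b_N}s_N$, so that $s_N\to s$ and $b_N\to0$, but $b_N\neq0$. Identify $\Gamma_c$ with $\Z_p$. Choose continuous functions $k_N:\Z_p\to\Z_p$ with $k_N(w+b_N)=k_N(w)+1$. Take $h_N=hk_N^2$ for a fixed continuous function $h$, and put
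\[f_j=\lim_N\int hk_N^j\,d\LL_{\Sigma_N}\qquad(j=0,1,2).\]
Since $t_{q_N}\to2$, Lemma \ref{Lprops}(i) gives
\[f|_{y=0}=2f_2-s(f_2+2f_1+f_0)-s^{-1}(f_2-2f_1+f_0)\equiv-2f_0\pmod\kappa.\]
So $\kappa$ divides $f_0=\int h\,d\LL_\Sigma$ for every $h$. Hence it divides $\LL_\Sigma$ on this branch, a contradiction.
\end{proof}

\section{The Divisibility}\label{final}
We can now prove Theorem \ref{main}. We first remove the factor $\varpi$ from $D_\Sigma$, and then treat the other prime factors by induction on their corank.

Start with any list of length two. Suppose that the corank at the prime $(\varpi)$ of some branch is $r\geq1$. Choose a general $s$, and a point of characteristic $p$ and corank $r$ at which $\kappa$ vanishes. Choose $q$ so that case (b) of Lemma \ref{local} holds there. The resulting $r\times r$ matrix is non-zero modulo $\varpi$, so the corank at $(\varpi)$ drops. Adding a sequence never increases this corank on any branch, since $\kappa\not\equiv0\bmod\varpi$. So we reach a list for which $\varpi$ divides $D_\Sigma$ on no branch.

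By (\ref{euler}), this property persists in all extensions of the list, and the power of $\varpi$ dividing $\LL_\Sigma$ on each branch cannot increase. Extend the list until these powers are as small as possible, and call the result $\Sigma^0$. All lists below extend $\Sigma^0$.

We will repeatedly use the following consequence of (\ref{euler}). Let $\fP\neq(\kappa)$ be a height one prime of $R_\Sigma$. To prove $\ord_\fP D_\Sigma\leq\ord_\fP\LL_\Sigma$, it suffices to prove the same inequality for $\Sigma q$ at every height one prime contained in $(\fP,y)$. The corank at those primes is at most the corank at $\fP$.

\subsection{Primes of Corank One}
\begin{prop}\label{one}
If the height one prime $\fP$ has corank one, then $\ord_\fP D_\Sigma\leq\ord_\fP\LL_\Sigma$.
\end{prop}
\begin{proof}
Extending $\Sigma$, we may assume that its last member $q_0$ was added with a general $s_0$. Then the corank at $(y_0,\kappa_0)$ is one on each branch. On each branch $a$, choose a prime factor $\fP_a\subset(y_0,\kappa_0)$ of $D_\Sigma$. Every translate of $\fP_a$ has corank at most one. Put $J=2(p-1)$.

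Choose a general $s$. In particular, $\kappa$ is prime to $D_\Sigma\LL_\Sigma$. We can then choose the following characteristic zero points on $\kappa=0$:
\begin{itemize}
\item a zero $z$ of $\fP$ of corank one;
\item for each $a$, two zeros $z_a,z_a'$ of $\fP_a$ of corank one, such that no other prime factor of $D_\Sigma$ vanishes at $z_a$, and $z_a\eps^{-i}$ has corank at most one for $1\leq i\leq2J$.
\end{itemize}
These conditions are Zariski open and dense on every component of the relevant intersection. The set $\fP_a=\kappa=0$ contains the whole line on which $X_a$ and the $y_q$ vanish. So $z_a$ and $z_a'$ can be taken close to any prescribed $\Q_p$-points of that line. We can therefore satisfy the hypothesis of Lemma \ref{cheb} with $\mathcal A=\{z_a\}$, and with $\mathcal B$ consisting of $z$, the $z_a'$, and those $z_a\eps^{-i}$ $(1\leq i\leq2J)$ that have corank one.

Choose $q$ accordingly, and write $D=D_{\Sigma q}$ and $\LL=\LL_{\Sigma q}$. By Lemma \ref{local}, $D$ vanishes to order exactly one at the points of $\mathcal B$, and to order at least two at the points of $\mathcal A$.

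On the branch of $\fP$, (\ref{euler}) shows that $\LL$ has a prime factor $\fF\in(y,\kappa)$. By the choice of $\Sigma^0$, the series $\fF|_{y=0}$ is non-zero modulo $\varpi$. It is divisible by $\kappa$, whose lowest coefficient is a non-unit. So $\fF$ is visible.

\emph{Claim: $\fF$ divides $D$.} Suppose not. By Proposition \ref{chain}(i), its successive translates in either direction divide $\LL$ until one of them divides $D$. By (\ref{euler}), $\LL$ has at most $J$ prime factors in $(y,\kappa)$, counting all branches. So if no translate divides $D$ within $J$ steps in one direction, then the translates are periodic and none divides $D$. This contradicts Proposition \ref{chain}(ii). Hence $\eps^j\fF$ and $\eps^{-j'}\fF$ divide $D$, for some $1\leq j,j'\leq J$.

Let $a$ be the branch of $\eps^j\fF$. This prime vanishes at $z_a'$, where $D$ has order one. So the quotient $D/\eps^j\fF$ is a unit at $z_a'$, and its restriction to $y=0$ is prime to both $\fP_a$ and $\kappa$. It is therefore also a unit at $z_a$. Thus $\eps^j\fF$ has order at least two at $z_a$, and its restriction to $y=0$ is divisible by $\fP_a$.

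Translate by $\eps^{-i}$, where $i=j+j'$. We find that $\eps^{-i}\fP_a$ divides $D_\Sigma$, so that $z_a\eps^{-i}\in\mathcal B$. We also find that $D$ has order at least two at this point. This contradiction proves the claim.

Now $\fF$ vanishes at $z$, where $D$ has order one. So $D/\fF$ is a unit at $z$, and $D$ divides $\LL$ in the local ring there. Setting $y=0$ and cancelling $\kappa^2$ gives the proposition.
\end{proof}

\subsection{The General Case}
\begin{proof}[Proof of Theorem \ref{main}]
We show that $\ord_\fP D_\Sigma\leq\ord_\fP\LL_\Sigma$ for every $\Sigma$ extending $\Sigma^0$ and every prime factor $\fP$ of $D_\Sigma$. We use induction on the corank $r$ of $\fP$. The case $r=1$ is Proposition \ref{one}.

Let $r\geq2$. Choose a general $s$, and a characteristic zero point $z$ of corank $r$ on $\fP=\kappa=0$. Choose $q$ so that case (b) of Lemma \ref{local} holds at $z$. Suppose that a height one prime $\fP'\subset(\fP,y)$ still has corank $r$. Then, near $(z,0)$, it divides every entry of the matrix, and in particular the entry $f$. As $f$ is a regular parameter, it generates $\fP'$ there, so $\fP'\subset(y,\kappa)$. But the corank at $(y,\kappa)$ is one, since $\kappa\nmid D_\Sigma$. So every such $\fP'$ has corank less than $r$, and the induction goes through.

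Thus $D_{\Sigma^0}$ divides $\LL_{\Sigma^0}$ in $R_{\Sigma^0}$. Set all the $y_q$ equal to zero. The factors $\kappa$ remain non-zero, by condition (ii) of admissibility, so they can be cancelled in (\ref{euler}). Hence $D_\emptyset$ divides $L_p(\Phi)$ in $\Lambda$. By Lemma \ref{Lprops}(iii), $D_\emptyset$ is non-zero on each branch. The ideal generated by $L_p(\Phi)$ is stable under inversion, by the functional equation, so the theorem follows from (S4).
\end{proof}

\begin{proof}[Proof of Corollary \ref{curves}]
At the trivial character, the corank of $C_\emptyset$ is that of $\Sel_{p^\infty}(E/K)$. A determinant vanishes to order at least the corank of its matrix, which gives the inequalities.

If $L(E/K,1)\neq0$, then $L_p(E)(\mathbf 1)\neq0$ by the interpolation formula. So the cokernel of the matrix at $\mathbf 1$ is finite, of order dividing $L_p(E)(\mathbf 1)$. By duality, $\Sel_{p^\infty}(E/K)$ is a subquotient of the dual of this cokernel.

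Finally, (H3) holds for all large $p$, by Serre's open image theorem for a pair of curves \cite{Ser} and Faltings' isogeny theorem. The primes with $a_v\in\{0,\pm1\}$ have density zero, and for large $p$ the Hasse bound shows that these are the only ones at which (H2) fails.
\end{proof}

\begin{rem}
Restricting $L_p(E)$ to a $\Z_p$-extension of $K$ cannot lower its order of vanishing. So the rank of $E(K)$ is also bounded by the order of vanishing of the cyclotomic and of the anticyclotomic $p$-adic $L$-function.
\end{rem}

\end{document}
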